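\documentclass[10pt,twoside,leqno,a4paper]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem{Example}{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\de}{\partial}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\Re}{\operatorname{Re}}
\begin{document}
\title{Sharp H\"older estimates for the Monge--Amp\`ere equation
with bounded density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
We determine how the exponent in Caffarelli's $C^{1,\alpha}$ theorem for
$\lambda\le\det D^2u\le\Lambda$ depends on the ratio $L=\Lambda/\lambda$.
Every $\alpha<L^{-1/2}$ is admissible, {\em in every dimension}.
For $n\ge3$ this is optimal up to an absolute factor.
For $n=2$ the best exponent is exactly $\arctan L^{-1/4}/\arctan L^{1/4}$,
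and it is attained. The dimension-free estimate comes from a maximum principle
for a function of three collinear points.
\end{abstract}
\begin{description}
\item {\textsc{Key Words:}} Monge--Amp\`ere equation, measurable density,
optimal H\"older exponent, strict convexity
\item {\textsc{MSC 2020 Subject Classification:}} 35J96, 35B65, 35J15
\end{description}

\section{Introduction}
\label{sec:intro}
Let $\Omega\subset\R^n$, $n\ge2$, be open and convex, and let $u$ be a convex
function such that
\begin{equation}
\label{MA}
0<\lambda\le\det D^2u\le\Lambda\qquad\qquad\mathrm{in\ }\Omega.
\end{equation}
We understand \eqref{MA} in the sense of Alexandrov:
$\lambda|E|\le|\de u(E)|\le\Lambda|E|$ for every Borel set $E\subset\Omega$.
No continuity of the density is assumed. We set $L=\Lambda/\lambda$.
The basic regularity result for \eqref{MA} is the following.
\begin{Theorem}[Caffarelli~\cite{C1,C2}]
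\label{thm:caff}
There is $\alpha>0$, depending only on $n$ and $L$, such that every strictly convex
solution to \eqref{MA} belongs to $C^{1,\alpha}_\loc(\Omega)$.
\end{Theorem}
Strict convexity is automatic if $n=2$, and it cannot be dispensed with if $n\ge3$;
see \cite{F}. We denote by $\alpha_n(L)$ the supremum of the exponents
$\alpha\le1$ for which Theorem~\ref{thm:caff} holds.
Forzani and Maldonado~\cite{FM} gave an explicit lower bound in terms of the
engulfing constant of the sections of $u$, which depends on both $n$ and $L$.
Examples with a small exponent are due to Wang~\cite{W}.
In the plane, the optimal integrability exponent of $D^2u$ was recently found
by Lu, Yan, Yu and Zhou~\cite{LYYZ}.
To our knowledge, neither the value of $\alpha_n(L)$ nor its order of magnitude
was known in any dimension.

The model for this question is the linear equation
\begin{equation}
\label{linear}
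\operatorname{div}(A\nabla w)=0,
\end{equation}
where $A$ is symmetric and measurable, with eigenvalues between two positive
constants of ratio $M$. In two variables, Piccinini and Spagnolo~\cite{PS} showed
that the best H\"older exponent is $M^{-1/2}$ in general, and
$\frac4\pi\arctan M^{-1/2}$ for isotropic $A$.
Ricciardi~\cite{R} obtained a finer sharp estimate under the condition $\det A\equiv1$.
Nothing similar survives for $n\ge3$: Guerra~\cite{G} has shown that the
exponent can then be as small as $\exp(-c_n\sqrt M)$.

The derivatives of a smooth solution to \eqref{MA} satisfy \eqref{linear} with
$A=(D^2u)^{-1}$. For this matrix the determinant is controlled, but the eigenvalues
are not. Our main result shows that the Piccinini--Spagnolo exponent nevertheless
holds for \eqref{MA}, and that it holds in all dimensions.
\begin{Theorem}[Main result]
\label{thm:main}
Let $L\ge1$.
\begin{itemize}
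\item[(i)]
For every $n\ge2$, the strictly convex solutions to \eqref{MA} belong to
$C^{1,\alpha}_\loc(\Omega)$ for all $\alpha<L^{-1/2}$.
\item[(ii)]
If $n=2$, then
\begin{equation}
\label{alpha2}
\alpha_2(L)=\frac{\arctan L^{-1/4}}{\arctan L^{1/4}},
\end{equation}
and all solutions to \eqref{MA} belong to $C^{1,\alpha_2(L)}_\loc(\Omega)$.
\item[(iii)]
There is an absolute constant $C$ such that, for every $n\ge3$,
\[
L^{-1/2}\le\alpha_n(L)\le CL^{-1/2}.
\]
Moreover, $\kappa_n=\limsup_{L\to\infty}L^{1/2}\alpha_n(L)$ satisfies
$\kappa_n\le4$ for $n\ge3$, and $\lim_{n\to\infty}\kappa_n\le\sqrt{e/2}<1.17$.
\end{itemize}
\end{Theorem}
Thus the best exponent has order $L^{-1/4}$ in the plane and order $L^{-1/2}$ in
every higher dimension. For large $n$ and $L$, the bound in (i) is within
$17\%$ of the true value. We do not determine the exact value of $\alpha_n(L)$
for $n\ge3$. The second exponent of \cite{PS} also appears, since \eqref{alpha2}
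equals $\sigma/(2-\sigma)$ with $\sigma=\frac4\pi\arctan M^{-1/2}$ and $M=L^{1/2}$.

Part (i) is deduced from an explicit modulus of convexity. Let $\ell$ be a
supporting affine function of $u$ at $x_0$, and suppose that the section
$S=\{u<\ell+h\}$ is compactly contained in $\Omega$. We prove that, for every
$\varepsilon>0$ and $x\in S$,
\begin{equation}
\label{modulus}
u(x)-\ell(x)\ge\frac{\varepsilon h}{1+\varepsilon}
\left(\frac{|x-x_0|}{\diam S}\right)^{\beta},
\qquad \beta=1+(1+\varepsilon)^{n/2}L^{1/2}.
\end{equation}

Theorem~\ref{thm:main} applies to the optimal transport map for the quadratic cost
between two bounded domains, when the target is convex and the densities $f,g$ are
bounded above and away from zero. Indeed, by \cite{C3} its potential is a strictly
convex solution to \eqref{MA}, with $L=(\sup f\,\sup g)/(\inf f\,\inf g)$.

The theorem also gives an estimate for the planar equation \eqref{linear} whose
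exponent depends on $\det A$ alone, and not on $M$. Let $J$ be the rotation by $\pi/2$.
\begin{Corollary}
\label{cor:main}
Let $D\subset\R^2$ be a simply connected domain, and let $A$ be symmetric, measurable
and uniformly elliptic in $D$, with $\lambda\le\det A\le\Lambda$.
Let $U=(w^1,w^2)$ be an injective, sense-preserving map whose components are
$H^1_\loc$ solutions to \eqref{linear}. Define the conjugate map $V=(v^1,v^2)$ by
$\nabla v^j=JA\nabla w^j$. Then $V\circ U^{-1}$ is locally H\"older continuous with
the exponent \eqref{alpha2}, and this exponent cannot be increased.
\end{Corollary}
The case $\det A\equiv1$ of \cite{R} corresponds to $L=1$, where the exponent is $1$.

The upper bounds in Theorem~\ref{thm:main} are given by two homogeneous solutions.
\begin{Example}[Sharpness for $n=2$]
\label{ex:plane}
Let $K=L^{1/2}$ and $\beta=\pi/(2\arctan K^{-1/2})$. Set
\[
G(\xi,z)=\Re\big(|z|+i\xi/\sqrt K\big)^\beta\quad\text{if }|\xi|\le|z|,
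\qquad G(\xi,z)=-G(z,\xi)\quad\text{if }|z|\le|\xi|.
\]
Then $u(x)=\max_{\xi\in\R}\{\xi x_1+G(\xi,x_2)\}$ satisfies
$K^{-1}\le\det D^2u\le K$ in $\R^2$, and $u(x_1,0)$ is a positive multiple of
$|x_1|^{1+\alpha}$, with $\alpha$ equal to \eqref{alpha2}.
\end{Example}
\begin{Example}[Sharpness for $n\ge3$]
\label{ex:space}
Fix $0<c<n(n-2)/(4(n-1))$. For large $\beta$ let
\begin{gather*}
\gamma=\frac{\beta-2}{n-1},\qquad m=\frac{2\beta}{\beta+\gamma},\qquad
k=\frac{2(\beta-2)}{\beta+\gamma},\\
a=\frac{\beta-2c}{\gamma},\qquad b=1+a-c.
\end{gather*}
For $(t,z)\in\R\times\R^{n-1}$ and $r=|z|$, set $v(0,0)=0$ and
\[
v(t,z)=\begin{cases}
|t|^\beta+a\,r^2|t|^{-\gamma}&\text{if }r^2\le|t|^{\beta+\gamma},\\
b\,r^m+c\,t^2r^k&\text{if }r^2\ge|t|^{\beta+\gamma}.
\end{cases}
\]
Then $v$ and its Legendre transform $u$ are strictly convex solutions to \eqref{MA}
in $\R^n$, with $L=(R+o(1))\beta^2$ as $\beta\to\infty$, where
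\begin{equation}
\label{R}
R=\frac1{2c}\max\left\{\frac{n}{(n-2)(1-c/n)^{n-1}},\
\frac{n^2}{n(n-2)-4c(n-1)}\right\}.
\end{equation}
Moreover, $u(t,0)$ is a positive multiple of $|t|^{1+1/(\beta-1)}$.
\end{Example}
The form of Example~\ref{ex:space} is modelled on the planar examples in \cite{W}.
Both examples are checked in the Appendix, where the upper bounds in (ii) and (iii)
are deduced. Section~\ref{sec:all} contains the proof of (i), and
Section~\ref{sec:plane} the proofs of the estimate in (ii) and of
Corollary~\ref{cor:main}.

\subsubsection*{Notation and standard facts}
We write $\bra\cdot,\cdot\ket$ for the scalar product, and subscripts denote partial
derivatives. We use the following facts, for which we refer to \cite{F}.
\begin{itemize}
\item[(a)]
On a smooth, bounded, uniformly convex domain, the Dirichlet problem for
$\det D^2u=f$ with smooth data and $f>0$ has a convex solution which is smooth up to
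the boundary \cite{CNS}. Alexandrov solutions are stable under approximation of the
data. Hence a solution to \eqref{MA} is, on every ball compactly contained in
$\Omega$, a uniform limit of smooth solutions to \eqref{MA}. Likewise, a solution on a
bounded convex domain $S$ with constant boundary values is a locally uniform limit
of smooth solutions with the same boundary value on smooth uniformly convex domains
exhausting $S$, and the minimum values converge.
\item[(b)]
If $u$ is a strictly convex solution to \eqref{MA}, then $\nabla u$ is a homeomorphism
onto an open set. On the convex open subsets of this set, the Legendre transform $u^*$
is a strictly convex solution to $\Lambda^{-1}\le\det D^2u^*\le\lambda^{-1}$, and
$\nabla u^*=(\nabla u)^{-1}$. The ratio $L$ is unchanged.
\end{itemize}

\section{Proof of Theorem~\ref{thm:main}--(i)}
\label{sec:all}
We apply the maximum principle to a concavity function of the type introduced by
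Korevaar~\cite{K}. The harmonic mean of the Hessians at the two endpoints enters as in
\cite{ALL}. Related multi-point arguments are used in \cite{C4} for optimal transport
and in \cite{AC} for moduli of convexity. Our gain comes from moving the intermediate
point in the direction opposite to the endpoints.
\begin{Lemma}[Three-point inequality]
\label{lem:three}
Let $S\subset\R^n$ be bounded, open and convex. Let $v\in C(\overline S)$ be a convex
solution to \eqref{MA} in $S$, with $v=h$ on $\de S$ and $\min v=0$.
Let $\varepsilon>0$ and $\beta\ge1+(1+\varepsilon)^{n/2}L^{1/2}$.
Then, for all $x,y\in S$ and $t\in[0,1]$,
\begin{equation}
\label{three}
(1+\varepsilon)\big[(1-t)v(x)+tv(y)\big]-v\big((1-t)x+ty\big)
\ge\varepsilon h\,t(1-t)\left(\frac{|x-y|}{\diam S}\right)^\beta.
\end{equation}
\end{Lemma}
\begin{proof}
By (a) and continuity in $\beta$, we may assume that $v$ is smooth and that
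\begin{equation}
\label{strict}
(\beta-1)^2>(1+\varepsilon)^nL.
\end{equation}
Let $V=(1+\varepsilon)v$ and $\rho(\zeta)=\varepsilon h(|\zeta|/\diam S)^\beta$.
On $\overline S\times\overline S\times[0,1]$ consider
\[
F(x,y,t)=(1-t)V(x)+tV(y)-v(z)-t(1-t)\rho(y-x),\qquad z=(1-t)x+ty.
\]
We must show that $F\ge0$. By convexity of $v$,
\[
F\ge\varepsilon\big[(1-t)v(x)+tv(y)\big]-t(1-t)\rho(y-x).
\]
Since $v\ge0$ and $\rho(y-x)\le\varepsilon h$, this gives $F\ge0$ when $x$ or $y$
lies on $\de S$, when $t\in\{0,1\}$, and when $x=y$.
Suppose that $F$ has a negative minimum. It is then attained at a point with
$x,y\in S$, $0<t<1$ and $\zeta=y-x\ne0$. From now on $\rho$ and its derivatives are
evaluated at $\zeta$. The conditions $\nabla_xF=\nabla_yF=0$ read
\begin{equation}
\label{first}
\nabla V(x)-\nabla v(z)=-t\nabla\rho,\qquad
\nabla V(y)-\nabla v(z)=(1-t)\nabla\rho.
\end{equation}

Let $P=D^2V(x)$, $Q=D^2V(y)$ and $B=D^2v(z)$. These matrices are positive definite.
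Given $X,Y\in\R^n$ and $\mu\in\R$, put $w=(1-t)X+tY$. Along the line
$s\mapsto(x+sX,y+sY,t+s\mu)$, the intermediate point is
$z+s(w+\mu\zeta)+s^2\mu(Y-X)$. The second derivative of $F$ along this line at
$s=0$ is nonnegative, that is,
\begin{align*}
0\le{}&(1-t)\bra PX,X\ket+t\bra QY,Y\ket-\bra B(w+\mu\zeta),w+\mu\zeta\ket\\
&+2\mu\bra\nabla V(y)-\nabla v(z),Y\ket-2\mu\bra\nabla V(x)-\nabla v(z),X\ket\\
&-2\mu(1-2t)\bra\nabla\rho,Y-X\ket+2\mu^2\rho
-t(1-t)\bra D^2\rho\,(Y-X),Y-X\ket.
\end{align*}
The last term is nonpositive, because $\rho$ is convex. By \eqref{first}, the three
terms containing gradients add up to
\[
2\mu\bra\nabla\rho,(1-t)Y+tX-(1-2t)(Y-X)\ket=2\mu\bra\nabla\rho,w\ket.
\]
Now let $H=\big((1-t)P^{-1}+tQ^{-1}\big)^{-1}$. For an arbitrary $w\in\R^n$, the choice
$X=P^{-1}Hw$, $Y=Q^{-1}Hw$ gives $(1-t)X+tY=w$ and
$(1-t)\bra PX,X\ket+t\bra QY,Y\ket=\bra Hw,w\ket$. Therefore
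\begin{equation}
\label{second}
\bra Hw,w\ket\ge\bra B(w+\mu\zeta),w+\mu\zeta\ket
-2\mu\big(\bra\nabla\rho,w\ket+\mu\rho\big)
\end{equation}
for all $w\in\R^n$ and $\mu\in\R$.

We use \eqref{second} twice. With $\mu=0$ it gives $H\ge B$.
With $w=\zeta$ and $\mu=-\beta$ the last term vanishes, since
$\bra\nabla\rho,\zeta\ket=\beta\rho$, and we obtain
\[
\bra H\zeta,\zeta\ket\ge(\beta-1)^2\bra B\zeta,\zeta\ket.
\]
Hence all the eigenvalues of $B^{-1/2}HB^{-1/2}$ are at least $1$, and the largest
is at least $(\beta-1)^2$. It follows that
\[
\det H\ge(\beta-1)^2\det B\ge(\beta-1)^2\lambda.
\]
On the other hand, the concavity of $\log\det$ yields
\[
\det H\le(\det P)^{1-t}(\det Q)^t\le(1+\varepsilon)^n\Lambda.
\]
These two inequalities contradict \eqref{strict}.
\end{proof}
\begin{proof}[Proof of \eqref{modulus} and of Theorem~\ref{thm:main}--(i)]
Apply \eqref{three} to $v=u-\ell$ with $y=x_0$. Discard the nonpositive term
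$-v((1-t)x+tx_0)$, divide by $1-t$ and let $t\to1$. This proves \eqref{modulus}.

Let now $u$ be strictly convex. Fix $x_0\in\Omega$ and a ball
$B^*\subset\nabla u(\Omega)$ centered at $p_0=\nabla u(x_0)$.
By (b), $u^*$ is $C^1$ and strictly convex in $B^*$. Hence there are $h>0$ and a
neighborhood $N$ of $p_0$ such that every section of $u^*$ of height $h$ based at
a point of $N$ contains $N$ and is compactly contained in $B^*$.
If $p=\nabla u(x)$ and $q=\nabla u(y)$ belong to $N$, then \eqref{modulus} for $u^*$
and convexity give
\[
c|p-q|^\beta\le u^*(p)-u^*(q)-\bra y,p-q\ket\le\bra x-y,p-q\ket,
\]
with $c>0$ independent of $p$ and $q$. Thus
$|\nabla u(x)-\nabla u(y)|\le C|x-y|^{1/(\beta-1)}$ near $x_0$.
Since $1/(\beta-1)=(1+\varepsilon)^{-n/2}L^{-1/2}$ and $\varepsilon>0$ is arbitrary,
(i) follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}--(ii) and of Corollary~\ref{cor:main}}
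\label{sec:plane}
In this section $n=2$. Multiplying $u$ by a constant, we assume that
$\lambda=K^{-1}$ and $\Lambda=K$, where $K=L^{1/2}$. We set
\[
\beta=\frac{\pi}{2\arctan K^{-1/2}}\ge2,
\]
so that $1/(\beta-1)$ is the right-hand side of \eqref{alpha2}.
We use the partial Legendre transform, a classical tool in two variables
(see, e.g., \cite{Li}). It turns \eqref{MA} into the inequalities
\begin{equation}
\label{cone}
0\le-K^{-1}G_{\xi\xi}\le G_{zz}\le-KG_{\xi\xi}.
\end{equation}
These are linear in $G$, so that solutions can be averaged.
\begin{Lemma}
\label{lem:plane}
Let $G$ be continuous on the square $[-r_0,r_0]^2$ and satisfy \eqref{cone} in the sense
of distributions in its interior. Assume that $G(0,0)=0$ and
$G(0,r_0)+G(0,-r_0)\ge2\delta>0$. Then there is $c=c(K,r_0,\delta)>0$ such that
\[
-G(r,0)-G(-r,0)\ge cr^\beta\qquad\text{for }0<r\le r_0.
\]
\end{Lemma}
\begin{proof}
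The class \eqref{cone} is closed under convex combinations and sums, under the
reflections of $\xi$ and of $z$, and under the map $G(\xi,z)\mapsto-G(z,\xi)$.
It therefore contains
\[
H(\xi,z)=\frac14\sum_{\pm,\pm}G(\pm\xi,\pm z)
\qquad\text{and}\qquad W(\xi,z)=H(\xi,z)-H(z,\xi).
\]
Both functions are even in each variable, concave in $\xi$ and convex in $z$.
Both are superharmonic in the variables $(\xi/\sqrt K,z)$.
Moreover, $W=0$ on the diagonals $|\xi|=|z|$. Since $H(r_0,0)\le H(0,0)=0$, we also
have $W(0,r_0)\ge H(0,r_0)\ge\delta$.

In the triangle $|\xi|\le z\le r_0$ we compare $W$ with
$\Gamma=\Re(z+i\xi/\sqrt K)^\beta$. This function is harmonic in $(\xi/\sqrt K,z)$, and
by the choice of $\beta$ it vanishes on the sides $|\xi|=z$.
On the top side, concavity gives $W(\xi,r_0)\ge\delta(1-|\xi|/r_0)$, whereas
$\Gamma(\xi,r_0)\le C(1-|\xi|/r_0)$ because $\Gamma$ is Lipschitz.
By the minimum principle, $W\ge(\delta/C)\Gamma$ in the triangle. In particular,
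\begin{equation}
\label{W}
H(0,s)-H(s,0)\ge(\delta/C)s^\beta\qquad\text{for }0<s\le r_0.
\end{equation}

Fix $r\le r_0$, and let $m=-H(r,0)\ge0$ and $s=r/(2\sqrt K)$.
For $|\xi|\le r$ we have $H(\xi,z)\ge H(\xi,0)\ge-m$. Thus $\Phi=H+m$ is nonnegative on
the ellipse $\xi^2+Kz^2\le r^2$, and by superharmonicity its mean value there is at
most $\Phi(0,0)=m$. The part of the ellipse where $|\xi|\le r/2$ and $|z|\ge s$ has
more than a quarter of the total area. On this part, by concavity in $\xi$ and
monotonicity in $|z|$,
\[
\Phi(\xi,z)\ge\tfrac12\Phi(0,z)\ge\tfrac12\Phi(0,s).
\]
Hence $\Phi(0,s)\le8m$. Since $-H(s,0)\le m$, the left-hand side of \eqref{W} is at
most $\Phi(0,s)$. We conclude that $8m\ge(\delta/C)s^\beta$, which is the assertion,
as $2m=-G(r,0)-G(-r,0)$.
\end{proof}
\begin{proof}[Proof of the estimate in Theorem~\ref{thm:main}--(ii)]
The solution $u$ is strictly convex and of class $C^1$.
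Let $E\subset\Omega$ be compact and convex, and let $\eta>0$ be such that the
$2\eta$-neighborhood of $E$ is compactly contained in $\Omega$.
Choose a point of $E$ as the origin and any orthonormal frame, and subtract the
tangent plane, so that $u(0)=0$ and $\nabla u(0)=0$. By strict convexity and the
uniform continuity of $\nabla u$, there are $r_0\in(0,\eta)$ and $\delta>0$,
independent of the point and of the frame, such that
\[
\pm u_{x_1}(\pm\eta,z)>2r_0\quad\text{for }|z|\le r_0,
\qquad u(x)\ge\delta\quad\text{for }r_0\le|x|\le2\eta.
\]
For $|\xi|,|z|\le r_0$ define
\[
G(\xi,z)=\min_{|x_1|\le\eta}\{u(x_1,z)-\xi x_1\}.
\]
The minimum is attained at the interior point where $u_{x_1}(x_1,z)=\xi$.
If $u$ is smooth, implicit differentiation gives
\[
G_{\xi\xi}=-\frac1{u_{x_1x_1}},\qquad G_{zz}=\frac{\det D^2u}{u_{x_1x_1}},
\]
and \eqref{cone} follows. In general we approximate $u$ as in (a). The corresponding
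functions $G$ converge uniformly, so that \eqref{cone} holds in the sense of
distributions. Since $G(0,0)=0$ and $G(0,\pm r_0)\ge\delta$, Lemma~\ref{lem:plane}
applies.

Let $0<r\le r_0$, and let $x^\pm$ be the points of the $x_1$-axis at which
$u_{x_1}=\pm r$. They lie on opposite sides of the origin, and
$-G(\pm r,0)=r|x^\pm|-u(x^\pm)\le r|x^\pm|$. Therefore
\begin{equation}
\label{line}
|x^+-x^-|\ge cr^{\beta-1}.
\end{equation}
Any two distinct, sufficiently close points $x,y\in E$ arise in this way. Indeed, we
take the $x_1$-axis in the direction $e=(y-x)/|y-x|$, and the origin at the point of
the segment $[x,y]$ where $u_{x_1}$ is the mean of its values at $x$ and $y$.
Then \eqref{line} reads $\bra\nabla u(y)-\nabla u(x),e\ket\le C|y-x|^\alpha$, with
$\alpha=1/(\beta-1)$. Consequently
\[
0\le u(y)-u(x)-\bra\nabla u(x),y-x\ket\le C|y-x|^{1+\alpha}.
\]
As $E$ is arbitrary, this means that $u\in C^{1,\alpha}_\loc(\Omega)$.
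\end{proof}
The passage from a planar conductivity to a convex potential by means of harmonic
coordinates is known; see \cite{DDO}. We have to verify that the potential solves
\eqref{MA} in the sense of Alexandrov.
\begin{proof}[Proof of Corollary~\ref{cor:main}]
By Meyers' theorem~\cite{M}, $U$ and $V$ belong to $W^{1,q}_\loc$ for some $q>2$.
Hence they are continuous, they map null sets to null sets, and the change of
variables formula holds for $U$. By a theorem of Alessandrini and Nesi~\cite{AN},
$\det DU>0$ a.e. In particular, $U^{-1}$ maps null sets to null sets as well.

Let $T=JV\circ U^{-1}$. We have $DV=DU\,AJ^T$ and
$(DU)^{-1}=J(DU)^TJ^T/\det DU$. Hence
\[
N:=J\,DV(DU)^{-1}=\frac{J\,DU\,A\,(DU)^TJ^T}{\det DU}
\]
is symmetric and positive definite a.e., with $\det N=\det A$.
As $|N|\det DU\le C|DU|^2$, the matrix $N\circ U^{-1}$ is locally integrable.
It is the distributional differential of $T$. To see this, let
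$\varphi\in C_c^\infty(U(D))$, and let $c_j$ be the $j$-th row of the cofactor matrix of
$DU$, which is a divergence-free field in $L^2_\loc$. Then
\begin{align*}
\int T^i\varphi_{y_j}\,dy&=\int(JV)^i\bra\nabla(\varphi\circ U),c_j\ket\,dx\\
&=-\int(\varphi\circ U)N_{ij}\det DU\,dx=-\int\varphi\,(N_{ij}\circ U^{-1})\,dy.
\end{align*}
It follows that, on every ball in $U(D)$, the continuous map $T$ is the gradient of a
convex function $u$. Since $T$ maps null sets to null sets, the Monge--Amp\`ere
measure of $u$ is absolutely continuous. Its density is therefore
$\det D^2u=\det A\circ U^{-1}$. Thus $u$ satisfies \eqref{MA}, and
Theorem~\ref{thm:main}--(ii) applies. The optimality of the exponent is shown
in the Appendix.
\end{proof}

\section*{Appendix}
\begin{proof}[Verification of Example~\ref{ex:plane}]
In the sector $|\xi|\le z$ the argument of $z+i\xi/\sqrt K$ ranges over
$[-\pi/(2\beta),\pi/(2\beta)]$. Hence $G$ vanishes on the diagonals. Being defined by
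odd reflection across them, $G$ is of class $C^1$. It is also of class $C^{1,1}_\loc$,
since it is piecewise smooth and homogeneous of degree $\beta\ge2$. In the same sector,
\[
G_{zz}=-KG_{\xi\xi}=\beta(\beta-1)\Re(z+i\xi/\sqrt K)^{\beta-2},
\]
and this is comparable to $|(\xi,z)|^{\beta-2}$, because
$(\beta-2)\pi/(2\beta)<\pi/2$. By symmetry, $G_{zz}$ and $-G_{\xi\xi}$ are comparable
to $|(\xi,z)|^{\beta-2}$ a.e.\ in the plane, and
\[
G_{zz}=-fG_{\xi\xi},\qquad f=K\ \text{ if }|\xi|<|z|,\qquad f=K^{-1}\ \text{ if }|\xi|>|z|.
\]
Therefore $U(\xi,z)=(-G_\xi,z)$ is a homeomorphism of the plane, locally bi-Lipschitz
away from the origin. The function $u$ is convex, as a supremum of convex functions.
It is of class $C^1$, with $\nabla u\circ U=(\xi,G_z)$. So $\nabla u$ is locally
Lipschitz away from the origin, and $\det D^2u\circ U=G_{zz}/(-G_{\xi\xi})=f$ a.e.
Hence $u$ satisfies \eqref{MA} with $\lambda=K^{-1}$ and $\Lambda=K$.
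Finally $G(\xi,0)=-|\xi|^\beta$, and so $u(x_1,0)$ is a positive multiple of
$|x_1|^{\beta/(\beta-1)}$. This proves the upper bound in \eqref{alpha2}.

The same example shows that Corollary~\ref{cor:main} is optimal. In the
$(\xi,z)$-plane take $A=\mathrm{diag}(f,1)$, so that $\det A=f$.
The fluxes of the components of $U$ are $(G_{zz},-G_{\xi z})$ and $(0,1)$, and both are
divergence free. The conjugate map is $V=(G_z,-\xi)$, whence $JV\circ U^{-1}=\nabla u$.
\end{proof}
\begin{proof}[Verification of Example~\ref{ex:space} and proof of
Theorem~\ref{thm:main}--(iii)]
By evenness it is enough to consider $t\ge0$. On the interface $r^2=t^{\beta+\gamma}$ we
have $r^m=t^2r^k=t^\beta$. The two expressions for $v$ agree there because $1+a=b+c$.
Their $t$-derivatives agree because $\beta-a\gamma=2c$.
Thus $v$ is $C^{1,1}_\loc$ away from the origin. As $\beta\to\infty$,
\[
m,k\to\frac{2(n-1)}n>1,\qquad a\to n-1,\qquad b\to n-c.
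\]
Since $v(s^{1/\beta}t,s^{1/m}z)=sv(t,z)$ for $s>0$, the function $v$ is $C^1$ also at
the origin when $\beta$ is large.

The Hessian of $v$ consists of a $2\times2$ block in the variables $(t,r)$ and of the
eigenvalue $v_r/r>0$, with multiplicity $n-2$. In the region $r^2<t^{\beta+\gamma}$, put
$\tau=r^2t^{-\beta-\gamma}\in[0,1]$. Then
\[
v_{tt}=t^{\beta-2}\big[\beta(\beta-1)+a\gamma(\gamma+1)\tau\big],\quad
v_{rr}=\frac{v_r}r=2at^{-\gamma},\quad v_{tr}=-2a\gamma rt^{-\gamma-1}.
\]
Using $(n-1)\gamma=\beta-2$, we find
\[
\det D^2v=(2a)^{n-1}\big[\beta(\beta-1)-a\gamma(\gamma-1)\tau\big].
\]
In the region $r^2>t^{\beta+\gamma}$, put $\tau=t^2r^{k-m}\in[0,1]$. Then
\begin{gather*}
v_{tt}=2cr^k,\qquad v_{tr}=2ck\,tr^{k-1},\qquad v_r/r=r^{m-2}(bm+ck\tau),\\
v_{rr}=r^{m-2}\big[bm(m-1)+ck(k-1)\tau\big].
\end{gather*}
Using $k+(n-1)(m-2)=0$, we find
\[
\det D^2v=2c\,(bm+ck\tau)^{n-2}\big[bm(m-1)-ck(k+1)\tau\big].
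\]

Let $\omega=(2n-2)^{n-1}$. As $\beta\to\infty$, uniformly for $\tau\in[0,1]$, the
first determinant is $\omega\beta^2\big(1-\tau/(n-1)+o(1)\big)$, and the second one tends to
\[
\frac{2c\,\omega}{n^n}\,(n-c+c\tau)^{n-2}\big[(n-c)(n-2)-c(3n-2)\tau\big].
\]
By the choice of $c$, this limit is positive on $[0,1]$. It is log-concave in $\tau$,
and so its minimum is taken at $\tau=0$ or at $\tau=1$. This minimum equals $\omega/R$,
with $R$ given by \eqref{R}.

Consequently, for large $\beta$ the Hessian of $v$ is positive definite off the
interface, and $v$ is strictly convex. It solves \eqref{MA} with
$L=(R+o(1))\beta^2$. Since $v$ grows superlinearly, (b) shows that $u=v^*$ is a strictly
convex solution in $\R^n$ with the same ratio. As $v(t,z)\ge v(t,0)=|t|^\beta$, the
function $u(t,0)$ is a positive multiple of $|t|^{\beta/(\beta-1)}$.

We have shown that $\alpha_n\big((R+o(1))\beta^2\big)\le1/(\beta-1)$.
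Since $\alpha_n$ is nonincreasing in $L$, this gives $\kappa_n\le\sqrt R$.
For $n=3$ and $c=3/16$ we have $R=16$. For $c=1$, which is admissible when $n\ge6$, we have
$R\to e/2$ as $n\to\infty$. Adding $x_{n+1}^2/2$ to a solution shows that
$\alpha_{n+1}(L)\le\alpha_n(L)$. Hence $\kappa_n$ is nonincreasing in $n$, with
$\kappa_3\le4$ and limit at most $\sqrt{e/2}$. Finally, $L^{1/2}\alpha_3(L)$ is bounded
on $[1,\infty)$, because $\alpha_3\le1$ and $\kappa_3\le4$. Together with (i), this
proves (iii).
\end{proof}

\end{document}
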